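\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}

\begin{document}
\title{Hamilton decompositions of sparse expanders and the random graph process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that with high probability every graph $G$ in the random graph process contains $\lfloor\delta(G)/2\rfloor$ edge-disjoint Hamilton cycles. This answers a question of Frieze. The main step is to prove that every $d$-regular digraph with spectral gap $\gamma d$ has a Hamilton decomposition, provided that $d\ge(\gamma^{-1}\log n)^{500}$. An analogous result holds for graphs of even degree. For degrees which are at least polylogarithmic, it confirms a conjecture on Hamilton decompositions of pseudorandom graphs.
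\end{abstract}
\maketitle

\section{Introduction}

In the random graph process $G_0,G_1,\dots$, the edges of $K_n$ arrive one at a time in a uniformly random order. Say that a graph has \emph{property $\mathcal A_k$} if it contains $\lfloor k/2\rfloor$ edge-disjoint Hamilton cycles and, for odd $k$, a further edge-disjoint matching of size $\lfloor n/2\rfloor$. Bollob\'as~\cite{Bol} and Ajtai, Koml\'os and Szemer\'edi~\cite{AKS} showed that whp the process has $\mathcal A_2$ from the moment its minimum degree reaches $2$. (Here \emph{whp} means with probability tending to $1$ as $n\to\infty$.) Bollob\'as and Frieze~\cite{BF} proved the corresponding statement for each fixed $k\ge1$.

At higher densities the cycles have to use nearly all of the edges. Frieze and Krivelevich~\cite{FK} achieved this in $G_{n,p}$ for constant $p$, and Knox, K\"uhn and Osthus did so whenever $np\gg\log n$.

\begin{thm}[Knox, K\"uhn and Osthus~\cite{KKO1}]\label{approx}
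Fix $\eta>0$. If $np/\log n$ is sufficiently large in terms of $\eta$, then whp there are $(1-\eta)np/2$ edge-disjoint Hamilton cycles in $G_{n,p}$.
\end{thm}

The error term was later removed. Together, the results of \cite{KKO2,KS,KO2} show that for any given $p=p(n)$, whp $G_{n,p}$ contains $\lfloor\delta(G_{n,p})/2\rfloor$ edge-disjoint Hamilton cycles. Ferber and Mond~\cite{FM} proved a directed analogue for $p\ge\log^{15}n/n$.

These results concern one prescribed moment of the process. Frieze~\cite[Problem~1]{Fr} asked whether the theorem of Bollob\'as and Frieze holds throughout it. The best result we know of is due to Chen, Chen, Im and Wang~\cite{CCIW}. They determined the hitting time for $k$ edge-disjoint Hamilton cycles when $k\le c\log n$, for a small constant $c$. We settle the whole range.

\begin{thm}\label{process}
Whp, for every $m$ with $0\le m\le\binom n2$, the graph $G_m$ has property $\mathcal A_{\delta(G_m)}$.
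\end{thm}

In particular, whp the hitting times for minimum degree $2k$ and for $k$ edge-disjoint Hamilton cycles agree for all $k$ simultaneously.

Our main tool is a deterministic decomposition theorem. If $D$ is a $d$-regular graph or digraph on $n$ vertices with adjacency matrix $A$, put $\lambda(D)=\|A-\frac dnJ\|$, where $J$ is the all-ones matrix. This is the second largest singular value of $A$. The authors of~\cite{KKO1} asked whether Theorem~\ref{approx} extends to sparse quasi-random graphs. Dragani\'c, Kim, Lee, Munh\'a Correia, Pavez-Sign\'e and Sudakov~\cite{DKL} showed that it does: if $d/\lambda(G)$ is large in terms of $\eta$, then $G$ contains $(1-\eta)d/2$ edge-disjoint Hamilton cycles. They conjectured that no edges need be left over.

\begin{conj}[\cite{DKL}]\label{conj}
There is a constant $C$ such that every $d$-regular graph $G$ with $d$ even and $\lambda(G)\le d/C$ has a Hamilton decomposition.
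\end{conj}

For $d$ linear in $n$, this follows from the theorem of K\"uhn and Osthus~\cite{KO1,KO2} on robust expanders. We prove it for polylogarithmic degrees, under a much weaker spectral condition, and for digraphs as well. In the next two theorems $\gamma\in(0,1]$ may depend on $n$.

\begin{thm}\label{digraph}
There is an $n_0$ such that every $d$-regular digraph $D$ on $n\ge n_0$ vertices with $\lambda(D)\le(1-\gamma)d$ and $d\ge(\gamma^{-1}\log n)^{500}$ has a decomposition into directed Hamilton cycles.
\end{thm}

\begin{thm}\label{graph}
There is an $n_0$ such that every $d$-regular graph $G$ on $n\ge n_0$ vertices with $d$ even, $\lambda(G)\le(1-\gamma)d$ and $d\ge(\gamma^{-1}\log n)^{1000}$ has a Hamilton decomposition.
\end{thm}

We have not optimized the exponents. Our method does need polylogarithmic degree, and Conjecture~\ref{conj} remains open for smaller $d$.

Under hypotheses of the same form as in Theorem~\ref{graph}, a single Hamilton cycle was recently found by Brada\v c and Janzer~\cite{BJ} and, with better exponents, by M\"uyesser~\cite{Mu}. Regular robust outexpanders of linear degree satisfy the conditions of Theorem~\ref{digraph} (see the end of Section~\ref{sec:convert}). So we also obtain a short proof, without the regularity lemma, of the existence theorem in~\cite{KO1}, and thus of Kelly's conjecture for large tournaments.

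Finally, in a random graph the regular subgraph to be decomposed can be chosen by an adversary.

\begin{cor}\label{resil}
Fix $\varepsilon>0$ and let $p\ge\log^{1001}n/n$. Whp, every even-regular spanning subgraph of $G_{n,p}$ of degree at least $(1/2+\varepsilon)np$ has a Hamilton decomposition.
\end{cor}

\section{Notation and organization of the paper}

Throughout, $n$ is sufficiently large and logarithms are natural. An event holds \emph{wvhp} if it fails with probability $O(n^{-c})$ for any prescribed constant $c$, where implicit constants may depend on $c$. We intersect polynomially many such events without comment.

For a graph $H$, we write $e_H(S,T)$ for the number of pairs $(u,v)\in S\times T$ with $uv\in E(H)$. The \emph{expansion} $h(H)$ is the minimum of $e_H(S,V(H)\setminus S)/|S|$ over all $S$ with $0<|S|\le|V(H)|/2$. For a function $f$ we put $f(S)=\sum_{v\in S}f(v)$. A function on the vertices of a bipartite graph is \emph{balanced} if it has the same sum on both vertex classes.

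Digraphs have no loops or parallel edges, but may have opposite edges. The bipartite graph $B(D)$ has two \emph{copies} $v^+,v^-$ of each vertex $v$ of $D$, and an edge $u^+v^-$ for each edge $uv$. We identify the edges of $D$ and $B(D)$, and write $D(S,T)$ for the subgraph of $B(D)$ induced by $S^+\cup T^-$. For a graph $G$, we define $B(G)$ by first replacing each edge by two opposite edges. If $X,Y\subseteq W$ are disjoint, an \emph{$(X,Y)$-linkage on $W$} is a set of vertex-disjoint directed paths covering $W$, whose first vertices form $X$ and whose last vertices form $Y$.

Section~\ref{sec:dev} collects facts about expansion and random sampling. In Section~\ref{sec:link} we show that a suitable regular digraph with a small set of sources and sinks decomposes \emph{exactly} into linkages. In Section~\ref{sec:convert} we construct small digraphs which close any three or four such linkages into Hamilton cycles with no edge to spare, and we deduce Theorem~\ref{digraph}. Section~\ref{sec:reg} contains the proofs of Theorem~\ref{graph} and Corollary~\ref{resil}, and of Theorem~\ref{process} for average degree at least $\log^{1001}n$. Section~\ref{sec:sparse} treats the earlier part of the process.

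Several ideas come from elsewhere. Random layerings were used by Alon~\cite{Al} for linear arboricity. Exchanging edges between $1$-factors in order to merge cycles is an ingredient of~\cite{KO1}. Our routers are multicoloured versions of the Hamilton routers of Bowtell, Montgomery, M\"uyesser and Pokrovskiy (see~\cite[Section~4]{Mu}), and switches made from a long cycle with attached paths appear in~\cite{HMMP,Mu}. The new feature here is that every edge of a router is used in every state. Section~\ref{sec:sparse} follows the plan of~\cite{KKO1}, with vertices of low degree treated separately as in~\cite{BF,KS}.

\section{Large deviation bounds and expansion}\label{sec:dev}

We use the Chernoff--Hoeffding bounds in the following form (see~\cite{JLR}). Suppose that $X$ has mean $\mu$ and is hypergeometric or a sum of independent indicators. Then $\mathbb P(X\le\mu/2)\le e^{-\mu/8}$, and wvhp $X=\mu+O(\sqrt{\mu\log n}+\log n)$. Also, a sum of $k$ independent variables with values in $[-b,b]$ is wvhp within $O(b\sqrt{k\log n})$ of its mean.

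\begin{lemma}\label{cuts}
Let $H$ be a graph on at most $2n$ vertices with $h(H)\ge h$. Keep its edges independently, each with probability at least $p$, where $ph\ge\log^{3/2}n$. Then wvhp the resulting graph has expansion at least $ph/2$.
\end{lemma}
\begin{proof}
The failure probability is at most $\sum_{s\ge1}(2n)^se^{-phs/8}$.
\end{proof}

\begin{lemma}\label{attach}
Let $C\subseteq V(H)$ and $h(H[C])\ge h>0$. Suppose that each vertex outside $C$ has at least $a>0$ neighbours in $C$, and each vertex in $C$ has at most $\Delta$ neighbours outside $C$. Then $h(H)\ge ah/(a+h+\Delta)$.
\end{lemma}
\begin{proof}
Consider a cut with $z$ edges, and let $S$ be a side with $|S\cap C|\le|C|/2$. Then $z\ge h|S\cap C|$ and $z\ge a|S\setminus C|-\Delta|S\cap C|$. Hence $|S|\le z(a+h+\Delta)/(ah)$.
\end{proof}

\begin{lemma}[Cheeger's inequality, see~\cite{SJ}]\label{cheeger}
Let $P$ be a doubly stochastic $N\times N$ matrix. If the bipartite graph with edge weights $P$ has weighted expansion at least $\phi$, then $\|P-J/N\|\le1-\phi^2/2$.
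\end{lemma}

We also need the matrix Chernoff bound~\cite{Tr}. Let $X_i$ be independent positive semidefinite $n\times n$ matrices with $\|X_i\|\le R$ and $\|\sum\mathbb EX_i\|\le\mu$. Then for $0<\varepsilon\le1$,
\begin{equation}\label{matrix}
\mathbb P\Big(\Big\|\sum X_i\Big\|\ge(1+\varepsilon)\mu\Big)\le n e^{-\varepsilon^2\mu/(3R)}.
\end{equation}
It implies that random vertex sets inherit expansion. Similar statements appear in~\cite{FHMV,Mu}. From now on we put
$$L=\lceil\gamma^{-1}\log n\rceil,\qquad\text{so that }L\ge\log n\text{ and }1/L=o(\gamma).$$

\begin{lemma}\label{sample}
Let $D$ be as in Theorem~\ref{digraph} and let $L^{-40}\le q\le1$. Let $S$ and $T$ be random vertex sets, possibly dependent, each of which is uniformly distributed among the sets of size $qn$. Then wvhp every vertex has $(1\pm L^{-2})qd$ inneighbours and outneighbours in each of $S$ and $T$, and $h(D(S,T))\ge\gamma qd/10$.
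\end{lemma}
\begin{proof}
The first assertion follows from the Chernoff bound. Let $M=A/d-J/n$ have singular value decomposition $U\Sigma V^{\mathsf T}$, and let $a_v$ be the row of $U\Sigma^{1/2}$ indexed by $v$, written as a column. By Cauchy--Schwarz,
$$|a_v|^2=(U\Sigma U^{\mathsf T})_{vv}\le(MM^{\mathsf T})_{vv}^{1/2}\le d^{-1/2}.$$
Moreover $\sum_va_va_v^{\mathsf T}=\Sigma$ has norm at most $1-\gamma$.

Suppose first that $S$ contains each vertex independently with probability $q$. By (\ref{matrix}) with $\mu=q(1-\gamma/2)$ and $\varepsilon=\gamma/4$, wvhp $\|\sum_{v\in S}a_va_v^{\mathsf T}\|\le q(1-\gamma/4)$. Conditioning on $|S|=qn$ multiplies the failure probability by at most $n+1$. The same argument applies to $T$ and the rows of $V\Sigma^{1/2}$. So wvhp the $S\times T$ submatrix of $M$ has norm at most $q(1-\gamma/4)$.

Take a set of $s\le qn$ vertices of $D(S,T)$, subtract the mean from its indicator function, and write the result as $(x,y)\in\mathbb R^S\times\mathbb R^T$. Then $|x|^2+|y|^2\ge s/2$ and $(\sum x_u)(\sum y_v)\le0$. The number of edges leaving the set is
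$$\sum_{uv}(x_u-y_v)^2\ge(1-L^{-2})qd(|x|^2+|y|^2)-2qd(1-\gamma/4)|x||y|\ge\frac{\gamma qds}{10}.\qedhere$$
\end{proof}

\section{Decompositions into linkages}\label{sec:link}

Expansion allows us to correct small errors in a degree sequence.

\begin{lemma}\label{flow}
Let $H$ be a bipartite graph with $h(H)\ge h>0$.
\begin{itemize}
\item[{\rm(i)}] If $g$ is balanced and $|g|\le h/2$, then there are edge weights in $[-1/2,1/2]$ for which each vertex $v$ has weighted degree $g(v)$.
\item[{\rm(ii)}] If the vertex classes have equal size and all degrees are $k\pm h/2$, then there are edge weights in $[1/(2k),3/(2k)]$ for which all weighted degrees are $1$. In particular, $H$ has a perfect matching.
\end{itemize}
\end{lemma}
\begin{proof}
Regard $g$ as a supply on one class and a demand on the other, and give each edge capacity $1/2$ in both directions. The net supply of a set $S$ is at most $\frac h2\min\{|S|,|V(H)\setminus S|\}$, which is at most the capacity of its cut. So (i) follows from the max-flow min-cut theorem. For (ii), apply (i) with $g(v)=k-d_H(v)$, add $1$ to each weight and divide by $k$.
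\end{proof}

Recall that if edge weights in $[0,1]$ on a bipartite graph have integer weighted degrees, then some subgraph has exactly these degrees. This is a consequence of total unimodularity.

\begin{lemma}\label{split}
Let $H$ be a bipartite graph on at most $2n$ vertices with $h(H)\ge m\xi>0$, where $\xi^2\ge(\Delta(H)/m)\log^2n$. Let $b_1,\dots,b_m$ be balanced integer functions with $\sum_sb_s(v)=d_H(v)$ and $b_s(v)=d_H(v)/m\pm\xi/100$ for all $s$ and $v$. Then $H$ decomposes into graphs $H_1,\dots,H_m$ with $d_{H_s}=b_s$.
\end{lemma}
\begin{proof}
Put $a(v)=d_H(v)/m$. Since $\xi\le\Delta(H)/m$, we have $\xi\ge\log^2n$. Choose edge-disjoint subgraphs $E_1,\dots,E_m$ by placing each edge in $E_s$ with probability $1/(2m)$. By Lemma~\ref{cuts} and the Chernoff bound, we may assume that $h(E_s)\ge\xi/4$ and $d_{E_s}=a/2\pm\xi/100$.

Suppose that $s<m$ and that $H_1,\dots,H_{s-1}$ have been found, avoiding $E_s\cup\dots\cup E_m$. Let $F$ consist of the unused edges outside this union, and put $k=m-s+1\ge2$. Then
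$$d_F=\sum_{j\ge s}(b_j-d_{E_j})=k(a/2\pm\xi/50).$$
Give the edges of $F$ weight $3/(2k)$ and those of $E_s$ weight $1/2$. The weighted degrees are $b_s\pm\xi/20$. By Lemma~\ref{flow}(i), we can change the weights on $E_s$, keeping them in $[0,1]$, so that the weighted degrees are exactly $b_s$. This yields $H_s\subseteq F\cup E_s$. Finally, the edges left after $m-1$ steps have degree function $b_m$.
\end{proof}

The next lemma is the first main ingredient of Theorem~\ref{digraph}. We split the digraph into regular pieces which are \emph{acyclic}. Edges leaving a source or entering a sink can never create a cycle, so they are available for correcting the degrees.

\begin{lemma}\label{linkages}
Let $K\ge\log n$ and $r\ge K^{14}$ be integers, and let $X,Y,I\subseteq[n]$ be disjoint with $|X|=|Y|$. Let $F$ be a digraph on $X\cup Y\cup I$ in which the copies in $X^+\cup Y^-$ have degree $0$ and all other copies have degree $r$. Suppose that $h(F(Y,X))\ge4r/K$, and that each vertex of $I$ has at least $4r/K$ outneighbours in $X$ and at least $4r/K$ inneighbours in $Y$. Then $F$ decomposes into $r$ $(Y,X)$-linkages on $X\cup Y\cup I$.
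\end{lemma}
\begin{proof}
We work in $F(Y\cup I,X\cup I)$. Call an edge \emph{inner} if both ends lie in $I$, and let $R$ be the spanning subgraph formed by the other edges. Lemma~\ref{attach} with $C=Y^+\cup X^-$ gives $h(R)\ge8r/K^2$. Put $m=K^7$ and $\xi=r/(K^2m)$.

For $s\in[m]$ and $v\in I$, choose independent uniform labels $\ell_s(v)\in[K]$. We define weights $w_s$ on the edges. All estimates below hold wvhp, and we fix labels which satisfy them.

An inner edge $e=uv$ is \emph{eligible} for $s$ if $\ell_s(v)=\ell_s(u)+1$. The number $N(e)$ of such $s$ is $(1+o(K^{-2}))m(K-1)/K^2$. Put $w_s(e)=1/N(e)$ if $e$ is eligible for $s$, and $w_s(e)=0$ otherwise.

For $u\in I$, let $a(u)$ and $i(u)$ be its numbers of outneighbours in $X$ and in $I$. Let $g_s(u)=1$ if $\ell_s(u)=K$, and $g_s(u)=-1/(K-1)$ otherwise, so that $\mathbb Eg_s(u)=0$. If $\ell_s(u)<K$, then $i(u)/K+O(\sqrt{r\log n})$ of the inner edges leaving $u$ are eligible for $s$. If $\ell_s(u)=K$, then none are. In both cases their total $w_s$-weight is
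\begin{equation}\label{inner}
(1-g_s(u))\,i(u)/m+o(\xi).
\end{equation}
For an edge $ux$ with $u\in I$ and $x\in X$, put
$$w_s(ux)=\frac1m\left(\frac12+g_s(u)\frac{i(u)}{a(u)}\right).$$
This is non-negative because $i(u)/a(u)\le K/4$. Since $\sum_sg_s(u)=O(\sqrt{m\log n})$, we have $\sum_sw_s(ux)\le2/3$. By (\ref{inner}), the $w_s$-degree of $u^+$ is $(i(u)+a(u)/2)/m+o(\xi)$.

Define the weights of the edges from $Y$ to $I$ symmetrically, using inneighbours and the label $1$ in place of $K$. Give the edges from $Y$ to $X$ weight $0$. For $x\in X$, the $w_s$-degree of $x^-$ is a sum of at most $r$ independent terms of size $O(K/m)$. So it differs from its mean, which does not depend on $s$, by $O(K\sqrt{r\log n}/m)=o(\xi)$. The same holds for $y^+$ when $y\in Y$. Thus at every copy, the $w_s$-degrees for different $s$ agree up to $o(\xi)$.

Now assign each edge $e$ independently to a class $s\in[m]$ with probability $w_s(e)$. Every inner edge is assigned. The unassigned edges form a graph $H\subseteq R$ which contains each edge of $R$ with probability at least $1/3$. So wvhp $h(H)\ge r/K^2=m\xi$. Wvhp the degrees of the classes at each copy also agree up to $o(\xi)$.

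Write $r=\sum_sr_s$ with each $r_s\in\{\lfloor r/m\rfloor,\lceil r/m\rceil\}$, and let $b_s(v)$ be $r_s$ minus the degree of $v$ in class $s$. These functions are balanced and sum to $d_H$, and $b_s=d_H/m+o(\xi)$. By Lemma~\ref{split}, we can distribute the edges of $H$ so that class $s$ becomes $r_s$-regular. By K\"onig's theorem it then decomposes into $r_s$ perfect matchings. Viewed in $F$, such a matching has no cycle, since $X$ consists of sinks, $Y$ consists of sources, and $\ell_s$ increases along its inner edges. So it is a $(Y,X)$-linkage.
\end{proof}

\section{Converting linkages into Hamilton cycles}\label{sec:convert}

\begin{defin}
Let $X,Y\subseteq W$ be disjoint sets of equal size. A digraph $N$ on $W$ is a \emph{$b$-router} for $(W,X,Y)$ if the following holds. For any bijections $\pi_1,\dots,\pi_b\colon Y\to X$, there is a decomposition of $N$ into $(X,Y)$-linkages $\mathcal P_1,\dots,\mathcal P_b$ on $W$ such that, for each $c$, adding the edges $y\pi_c(y)$ to $\mathcal P_c$ gives a single cycle.
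\end{defin}

In a $b$-router, the copies in $X^-\cup Y^+$ have degree $0$ and all other copies have degree $b$. The second main ingredient of Theorem~\ref{digraph} is the following lemma.

\begin{lemma}\label{router}
Let $k=L^{10}$, let $\kappa\ge L^2$ and let $t$ be a positive multiple of $2L$. Let $W\subseteq[n]$ be partitioned into parts $X,Z,U_0,\dots,U_k$ of size $t$ and parts $Q_1,\dots,Q_k$ of size $t/L$. Put $Y=U_k$ and $Q=\bigcup_iQ_i$. Let $\Gamma$ be a digraph on $W$ such that
\begin{itemize}
\item[{\rm(i)}] every vertex has $(1\pm1/L)\kappa|S|/t$ inneighbours and outneighbours in each part $S$;
\item[{\rm(ii)}] $h(\Gamma(U_{i-1},U_i))\ge\gamma\kappa/20$ for all $i\in[k]$, and $h(\Gamma(Q,Q))\ge\gamma\kappa L^9/20$.
\end{itemize}
Then for $b\in\{3,4\}$, $\Gamma$ contains a $b$-router for $(W,X,Y)$.
\end{lemma}

We postpone its proof and derive the decomposition theorem first.

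\begin{proof}[Proof of Theorem~\ref{digraph}]
Note that $n\ge d\ge L^{490}$. Put $m=L^{40}$ and $r=d/m$. Write $d=\sum_{g\in[m]}r_g$ with each $r_g\in\{\lfloor r\rfloor,\lceil r\rceil\}$, and write each $r_g$ as a sum of at most $r/2$ terms from $\{3,4\}$. We call $g$ a \emph{group} and these terms its \emph{blocks}. Let $t=qn$ be a multiple of $2L$ with $q=(1+o(1))L^{-30}$.

\smallskip
\textbf{Step 1: choosing the routers.} Choose a random set $W^*\subseteq V=V(D)$ of size $\lfloor n/L\rfloor$. Independently for each $g$, choose a random set $W_g\subseteq W^*$ with a random partition into parts of the sizes in Lemma~\ref{router}. Write $X_g,Y_g$ for its parts $X,Y$, and put $I_g=V\setminus W_g$. As $|W_g|=(1+o(1))L^{-19}|W^*|$, wvhp each vertex lies in at most $m/4$ of the sets $W_g$, and each pair of vertices lies in at most $2L^2$ of them. Each chosen set is uniformly distributed in $V$. So we may assume that the conclusions of Lemma~\ref{sample} hold for $V$, for $W^*$, and for all the parts and pairs of sets needed below.

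Put $p=1/(2L^2r)$. Independently place each edge of $D$ in at most one of the following digraphs:
\begin{itemize}
\item in $A_g$ with probability $1/(2m)$, for each group $g$;
\item in $\Gamma_\beta$ with probability $p$, for each block $\beta$ of each group $g$ such that $W_g$ contains both ends of the edge.
\end{itemize}
These probabilities sum to at most $1$. By Lemma~\ref{cuts} and the Chernoff bound, wvhp each $\Gamma_\beta$ satisfies the conditions of Lemma~\ref{router} with $\kappa=pqd=(1/2+o(1))L^8$. So for each block $\beta$ of group $g$, of size $b$ say, we can choose a $b$-router $N_\beta\subseteq\Gamma_\beta$ for $(W_g,X_g,Y_g)$.

Let $R_g$ consist of the edges of $A_g$ from $I_g\cup Y_g$ to $X_g$ and from $Y_g$ to $I_g$. Wvhp the following hold as well.
\begin{itemize}
\item[(a)] $h(R_g(Y_g,X_g))\ge\gamma qr/40$, and in $R_g$ each vertex of $I_g$ has between $qr/3$ and $qr$ outneighbours in $X_g$ and inneighbours in $Y_g$.
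\item[(b)] Every copy has degree at most $0.6r$ in $R_g$.
\end{itemize}

\smallskip
\textbf{Step 2: distributing the other edges.} Call the copies in $(W_g\setminus Y_g)^+\cup(W_g\setminus X_g)^-$ \emph{blocked} for $g$. Put $\tau_g(v)=0$ if the copy $v$ is blocked for $g$, and $\tau_g(v)=r_g$ otherwise. Then $\tau_g$ is balanced. The routers of group $g$ have total degree $r_g-\tau_g(v)$ at $v$. So the digraph $D'$ obtained by deleting all routers from $D$ has degree function $\sum_g\tau_g$. We will decompose $D'$ into digraphs $D_g\supseteq R_g$ with degree functions $\tau_g$.

Begin by placing $R_g$ in $D_g$. Next assign each remaining edge of $D'$ inside $W^*$ to a uniformly random group $g$ for which $W_g$ contains neither end. There are at least $m/2$ such groups, and each copy has degree at most $2d/L$ into $W^*$. So wvhp this adds $O(r/L)$ edges of each group at each copy.

Now consider a copy $w$ of a vertex of $W^*$. By (b), it still needs between $r/3$ and $r_g$ edges of each group $g$ for which it is not blocked. These needs add up to the number of unassigned edges at $w$, which is therefore at least $d/4$. All these edges have their other end outside $W^*$. Distribute them uniformly at random subject to meeting the needs of $w$ exactly, and do this independently for all $w$. Each edge goes to a given group with probability at most $5/m$. Together with (a), this shows that wvhp each copy of a vertex outside $W^*$ now has degree $O(r/L)$ in each $D_g$.

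The unassigned edges are exactly those of $H=B(D-W^*)$. We have
$$h(H)\ge\gamma d/10-2d/L\ge\gamma d/20.$$
The remaining needs $b_g=\tau_g-d_{D_g}$ are balanced, vanish outside $V(H)$ and sum to $d_H$. On $V(H)$ they equal $d_H/m+O(r/L)$. So Lemma~\ref{split} with $\xi=\gamma r/20$ completes the construction of the $D_g$.

\smallskip
\textbf{Step 3: forming the cycles.} By (a), Lemma~\ref{linkages} applies to $D_g$ with $K=L^{32}$. So $D_g$ decomposes into $r_g$ $(Y_g,X_g)$-linkages on $X_g\cup Y_g\cup I_g$. Share these among the blocks of $g$, giving $b$ linkages to a block of size $b$. Each linkage defines a bijection $Y_g\to X_g$. Decompose the router of each block according to its bijections. Each linkage in the router combines with the corresponding linkage in $D_g$ to form a Hamilton cycle of $D$. These cycles use every edge exactly once.
\end{proof}

It remains to construct the routers. We use a coloured digraph in which the edges can be recoloured so as to swap the ends of two paths of one colour, with no effect on the connections in any other colour.

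\begin{proof}[Proof of Lemma~\ref{router}]
The colours are the elements of $\mathbb Z_b$. Put $\ell=L^2$.

\smallskip
\textbf{Step 1: switches.} For a colour $c$, the \emph{gadget} $\Theta_c$ starts from two \emph{poles}, joined by three internally disjoint paths of lengths $4\ell$, $4\ell+2$ and $4\ell$. Along each path the edges alternate in direction, and both poles are sources. Associate with these paths the pairs of colours
$$(c,c+1),\qquad(c+1,c+2),\qquad(c+2,c).$$
Each path is coloured alternately with its two colours. Reading from the first pole, we begin with the first colour of each pair in \emph{state $0$}, and with the second in \emph{state $1$}.

Each of the three colours occurs on two of the paths. These form a cycle of length $2j$, where $j=4\ell$ for the colour $c$ and $j=4\ell+1$ for the other two. In the two states, the colour forms the two perfect matchings of this cycle. So we may label the cycle $v_1u_1v_2u_2\dots v_ju_j$ in such a way that the edges of this colour are $u_iv_i$ in state $0$ and $u_iv_{i+1}$ in state $1$, where $v_{j+1}=v_1$. Add new directed paths of length $4\ell$, which have this colour in both states, from $v_i$ to $u_{i+1}$. Do so for $1\le i<j$ if $j$ is odd, and for $2\le i<j$ if $j$ is even.

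If $j$ is odd, then in both states the colour forms one path from $u_1$ to $v_j$, on the same vertex set. In state $1$ this path visits
$$u_1,v_2,u_3,\dots,u_j,v_1,u_2,v_3,\dots,v_j.$$
If $j$ is even, then the colour forms two disjoint paths, whose union has the same vertex set in both states. They run from $u_1$ to $v_1$ and from $u_2$ to $v_j$ in state $0$. They run from $u_1$ to $v_j$ and from $u_2$ to $v_1$ in state $1$.

A \emph{switch} $T$ consists of disjoint gadgets $\Theta_c$ for $c\in\mathbb Z_b$, four \emph{terminals} $a,a',z,z'$, and the following new directed paths of length $4\ell+1$. For each $c$, use paths of colour $c$ to join in series the terminal $a$, the $c$-coloured path of $\Theta_{c-1}$, the $c$-coloured path of $\Theta_{c-2}$, and the vertex $u_1$ of $\Theta_c$. Also join $a'$ to $u_2$, join $v_1$ to $z$ and join $v_j$ to $z'$. Here the labels refer to the colour $c$ in $\Theta_c$. Then $|T|=O(L^4)$, and $T$ has the following property.

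\begin{itemize}
\item[($*$)] For any states of the gadgets, each colour forms two disjoint paths from $\{a,a'\}$ to $\{z,z'\}$. Changing the state of $\Theta_c$ swaps the last vertices of the two paths of colour $c$ and preserves the vertex set of their union. It preserves the ends and the vertex set of each path of every other colour.
\end{itemize}

\smallskip
\textbf{Step 2: embedding the switches.} Write $X=\{x_i\}$, $Z=\{z_i\}$ and $U_0=\{y_i\}$, with $i\in\mathbb Z_t$. We will embed $t$ switches in $\Gamma$, with terminals
\begin{equation}\label{terminals}
(x_i,x_{i+1},z_i,z_{i+1})\text{ for odd }i,\qquad(z_i,z_{i+1},y_i,y_{i+1})\text{ for even }i,
\end{equation}
so that all their other vertices are distinct and lie in $Q$.

Put $\kappa'=\kappa L^9$. By Lemma~\ref{flow}(ii), there is a doubly stochastic matrix $P$ supported on the edges of $\Gamma[Q]$, whose entries on these edges lie in $[1/(2\kappa'),3/(2\kappa')]$. Lemma~\ref{cheeger} gives $\|P-J/|Q|\|\le1-\gamma^2/3200$. As $\gamma^2\ell\ge\log^2n$, every product of at least $\ell$ factors from $\{P,P^{\mathsf T}\}$ has all its entries in $[1/(2|Q|),2/|Q|]$.

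Suppose that the ends of an oriented path have been mapped to $\alpha,\alpha'\in Q$. A \emph{bridge} is a random extension of this map to the path, chosen with probability proportional to the product of the entries of $P$ on the images of its edges. An internal vertex is mapped to $w$ with probability
$$M_1(\alpha,w)M_2(w,\alpha')/(M_1M_2)(\alpha,\alpha'),$$
where $M_1,M_2$ are nonempty products of $P$ and $P^{\mathsf T}$ determined by the position of the vertex. If the path has length at least $2\ell$, then one of these products has at least $\ell$ factors. Accordingly, the probability is
\begin{equation}\label{bridge}
\text{at most }4M_1(\alpha,w)\quad\text{or at most }4M_2(w,\alpha').
\end{equation}
Both matrices are doubly stochastic and have entries $O(1/\kappa')$.

Map the switches independently, each in three rounds. First map each pole to a uniform vertex of $Q$, and each neighbour of a terminal to a uniform outneighbour or inneighbour, as appropriate, of that terminal in $Q$. Then map the three paths of each gadget by independent bridges. Finally map all remaining paths by independent bridges. Each bridge has length at least $4\ell$.

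Two given non-terminal vertices of a switch receive the same image with probability $O(1/\kappa')$. Unless they are internal to the same bridge, this follows by exposing one before the other and using (i) or (\ref{bridge}). If they are internal to the same bridge, we can expose the segment from one end up to the nearer of the two vertices, choosing the end so that the other vertex is internal to a remaining bridge of length at least $2\ell$. Then (\ref{bridge}) applies again. So a given switch is mapped non-injectively with probability $O(|T|^2/\kappa')=o(1)$.

For a non-terminal vertex $v$ of $T$ and $w\in Q$, consider the expected number of switches in which $v$ is mapped to $w$. For a pole this is $t/|Q|=L^{-9}$. For a neighbour of a terminal it is $O(\kappa/\kappa')=O(L^{-9})$ by (i). By (\ref{bridge}) and double stochasticity, each of the two later rounds increases the maximum of these expectations by a factor of at most $4$. So the expected number of other switches which meet a given switch in $Q$ is $O(|T|^2L^{-9})=o(1)$.

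Our bad events are that a switch is mapped non-injectively, and that two switches meet in $Q$. Each is independent of all bad events involving only other switches. The bad events involving any one switch have total probability $o(1)$. The asymmetric local lemma~\cite{MR} allows us to avoid all bad events if, for each of them, it and the events on which it depends have total probability at most $1/8$. So the required embedding exists.

\smallskip
\textbf{Step 3: covering the rest of $W$.} Each colour $c$ now forms disjoint paths from $X$ through $Z$ to $U_0$. Let $Q_i^c$ be the set of vertices in $Q_i$ which these paths miss. By ($*$), it does not depend on the states.

Treat the colours in turn. For each $i\in[k]$, consider $\Gamma(U_{i-1}\cup Q_i^c,U_i\cup Q_i^c)$, and delete the edges inside $Q_i$ and the edges given to earlier colours in this step. No edge of a switch remains. By (i), all degrees are $(1+O(1/L))\kappa$. The subgraph between $U_{i-1}$ and $U_i$ has expansion at least $\gamma\kappa/20-3$, so by Lemma~\ref{attach} the whole graph has expansion at least $\gamma\kappa/50$. By Lemma~\ref{flow}(ii) it has a perfect matching. This matching is a $(U_{i-1},U_i)$-linkage on $U_{i-1}\cup Q_i^c\cup U_i$, and we give it colour $c$.

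Let $N$ consist of all coloured edges. For any states of the gadgets, each colour is an $(X,Y)$-linkage on $W$.

\smallskip
\textbf{Step 4: merging the cycles.} Given $\pi_1,\dots,\pi_b$, add the edges $y\pi_c(y)$ to colour $c$. Each colour becomes a union of disjoint cycles covering $W$, and each of these cycles meets $Z$. Go through all pairs consisting of a switch and a colour $c$. If the two paths of colour $c$ in the switch lie on different cycles, change the state of its gadget $\Theta_c$. By ($*$), this merges those two cycles and preserves the vertex set of every other cycle of every colour. At the end, (\ref{terminals}) shows that $z_i$ and $z_{i+1}$ lie on the same cycle of colour $c$, for all $i$ and $c$. So each colour is a single cycle.
\end{proof}

We now justify the remark about robust outexpanders made in the introduction. Let $0<\nu\le\tau\le\alpha/4$ be constants, and let $D$ be $d$-regular with $d\ge\alpha n$. Suppose that whenever $\tau n<|S|<(1-\tau)n$, at least $|S|+\nu n$ vertices have at least $\nu n$ inneighbours in $S$. Consider the cut of $B(D)$ around $S^+\cup T^-$, where $s=|S|+|T|\le n$. It has at least $d\,\big||S|-|T|\big|$ edges. If $\big||S|-|T|\big|\le\nu s/4$, then it has at least $(d-2\tau n)|S|$ edges when $|S|\le\tau n$, and at least $\nu^2n^2/2$ edges otherwise. Hence $h(B(D))=\Omega(n)$, and by Lemma~\ref{cheeger}, Theorem~\ref{digraph} applies with constant $\gamma$.

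\section{Regular subgraphs of a random graph}\label{sec:reg}

We first pass from digraphs to graphs.

\begin{lemma}\label{orient}
Let $G$ be a $d$-regular graph on $n$ vertices, where $d\ge(\gamma^{-1}\log n)^{1000}$ is even. If $h(B(G))\ge\gamma d/10$, then $G$ has a Hamilton decomposition.
\end{lemma}
\begin{proof}
Independently orient each edge in either direction with probability $1/4$ each, and leave it unoriented otherwise. Let $D_1$ be the oriented part and $G'$ the rest. Since $h(G)\ge h(B(G))$, wvhp $h(G')\ge\gamma d/40$. The edges of $G$ contribute independent indicator variables to any cut of $B(D_1)$. So, as in Lemma~\ref{cuts}, wvhp $h(B(D_1))\ge\gamma d/80$. Wvhp we also have $|\beta|\le\gamma d/40$, where $\beta=d_{D_1}^--d_{D_1}^+$.

Put $f=d/2-d^+_{D_1}=(d_{G'}+\beta)/2$ and $V=V(G)$. As $\beta(V)=0$, we have $|\beta(S)|\le e_{G'}(S,V\setminus S)$ for all $S$. So $f(S)\ge|E(G'[S])|$, with equality for $S=V$. By Hakimi's theorem (see~\cite{Sch}), this is precisely the condition for $G'$ to have an orientation with outdegrees $f$. We obtain a $(d/2)$-regular orientation $D\supseteq D_1$ of $G$. By Lemma~\ref{cheeger}, $\lambda(D)\le(1-\gamma^2/3200)d/2$, and so Theorem~\ref{digraph} applies.
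\end{proof}

Theorem~\ref{graph} follows, since Lemma~\ref{sample} with $q=1$ gives $h(B(G))\ge\gamma d/10$.

Call a graph \emph{$(p,\lambda)$-jumbled} if $\big|e(S,T)-p|S||T|\big|\le\lambda\sqrt{|S||T|}$ for all vertex sets $S,T$. Induced subgraphs inherit this property, and deleting a matching increases $\lambda$ by at most $1$. For $np=\Omega(\log n)$, wvhp the adjacency matrix of $G_{n,p}$ satisfies $\|A-pJ\|=O(\sqrt{np})$ (see~\cite{FO} and \cite[Theorem~5.2]{LR}). Thus wvhp $G_{n,p}$ is $(p,O(\sqrt{np}))$-jumbled, and Corollary~\ref{resil} follows from the next lemma.

\begin{lemma}\label{half}
Fix $0<\varepsilon\le1$. Let $G$ be a $(p,\varepsilon pn/2)$-jumbled graph on $n$ vertices with $pn\ge\log^{1001}n$. Then every $r$-regular spanning subgraph $H$ of $G$ with $r$ even and $r\ge(1/2+\varepsilon)pn$ has a Hamilton decomposition.
\end{lemma}
\begin{proof}
If $s=|S|+|T|\le n$, then the number of edges of $B(H)$ leaving $S^+\cup T^-$ is
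$$rs-2e_H(S,T)\ge s(r-pn/2-\varepsilon pn/2)\ge\varepsilon pns/2.$$
As $r\le2pn$, we can apply Lemma~\ref{orient} with $\gamma=\varepsilon$.
\end{proof}

To find regular subgraphs of the largest possible degree we use Tutte's theorem. An \emph{$f$-factor} is a spanning subgraph with degree function $f$. For disjoint $S,T\subseteq V(H)$, put
$$R(S,T)=f(S)-f(T)+e_H(T,V(H)\setminus S),$$
and let $Q(S,T)$ count the components $C$ of $H-S-T$ with $f(C)+e_H(C,T)$ odd.

\begin{thm}[Tutte~\cite{Tu}]\label{tutte}
$H$ has an $f$-factor if and only if $R(S,T)\ge Q(S,T)$ for all disjoint $S,T$. Moreover, $R(S,T)-Q(S,T)\equiv f(V(H))\pmod2$.
\end{thm}

\begin{lemma}\label{factor}
Let $G$ be a $(p,\lambda)$-jumbled graph on $N$ vertices, with $p>0$ and $\lambda\ge1$. Let $f$ be a non-negative integer function on $V(G)$ with even sum. Then $G$ has an $f$-factor if one of the following holds.
\begin{itemize}
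\item[{\rm(i)}] $f$ takes values in $\{r-1,r\}$, where $r\ge2$ and $\delta(G)\ge r+100\lambda$.
\item[{\rm(ii)}] There are $K\ge100$ and $B>0$ such that $f\le B$ and $\lambda,B\le pN/K^3$, and each vertex has at least $pN/K$ neighbours in $A=\{v:f(v)\ge B/K\}$.
\end{itemize}
\end{lemma}
\begin{proof}
Delete the vertices with $f=0$ to obtain $H$. In both cases $\delta(H)\ge100\lambda$. Fix disjoint $S,T\subseteq V(H)$, and put $U=S\cup T$ and $R=R(S,T)$.

Suppose that $H-U$ has $j\ge2$ components, and let $C$ be the union of the $\lfloor j/2\rfloor$ smallest. There is no edge between $C$ and the other components, which have at least $|C|$ vertices. So $p|C|\le\lambda$. Hence
$$100\lambda|C|\le e_H(C,C\cup U)\le2\lambda|C\cup U|,$$
and so $|U|\ge49|C|\ge16j$. Thus $Q(S,T)\le\max\{1,|U|/16\}$. By the parity statement in Theorem~\ref{tutte}, it suffices to prove that $R\ge|U|/16$.

If $f(S)\ge\frac32f(T)$, then $R\ge f(U)/5\ge|U|/5$. So assume that $f(S)<\frac32f(T)$.

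(i) Here $|S|<3|T|$, so it is enough to show that $R\ge|T|$. If $p|T|\ge r+2\lambda$, then $R\ge e_H(T,T)-r|T|\ge\lambda|T|$. Otherwise
\begin{align*}
R&\ge(r-1)|S|+100\lambda|T|-e_H(S,T)\\
&\ge(r-1-p|T|)|S|+98\lambda|T|\ge89\lambda|T|.
\end{align*}

(ii) Here $|S\cap A|\le2K|T|$. It is enough to show that $e_H(T,V(H)\setminus S)\ge2B|T|$, as then $R\ge f(U)\ge|U|$. If $|T|\ge N/(10K^2)$, then $e_H(T,T)\ge(p|T|-\lambda)|T|\ge2B|T|$. Otherwise
$$e_H(T,S\cap A)\le\big(2Kp|T|+\sqrt{2K}\lambda\big)|T|\le\frac{pN|T|}{2K},$$
and so $e_H(T,A\setminus S)\ge pN|T|/(2K)\ge2B|T|$.
\end{proof}

\begin{lemma}\label{dense}
Whp, $G_m$ has property $\mathcal A_{\delta(G_m)}$ for all $m\ge\frac12n\log^{1001}n$.
\end{lemma}
\begin{proof}
Put $p=m/\binom n2$, $d=np$ and $\sigma^2=np(1-p)$. The probability that $G_{n,p}$ has exactly $m$ edges is at least $n^{-2}$. So any property which holds wvhp for $G_{n,p}$ holds whp for all these $G_m$ at once. In particular, we may assume that $G=G_m$ is $(p,O(\sqrt d))$-jumbled and that all its degrees are $d+O(\sigma\sqrt{\log n}+\log n)$. By~\cite{Bol} we may also assume that $G$ is Hamiltonian. Write $\delta=\delta(G)$.

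Let $c>0$ be a small absolute constant and put $\theta=\lceil c\sigma\rceil$. We claim that, unless $G$ is complete, each vertex has $\Omega(d)$ neighbours of degree at least $\delta+\theta$. If fewer than $n/4$ edges are missing, then $\theta=1$ and at least $n/2$ vertices have degree $n-1$, so the claim is clear.

Otherwise $\sigma^2\ge1/4$. In $G_{n,p}$, expose the edges at a vertex $v$, choose a set $U$ of $\lfloor d/3\rfloor$ of its neighbours, and expose the edges inside $U$. The degrees of the vertices in $U$ are now independent. Each is a constant plus a binomial variable of variance $\sigma'^2\ge\sigma^2/2\ge1/8$. The largest point probability of such a variable is $O(1/\sigma')$ and is bounded away from $1$. So each degree avoids any given interval of $\theta$ consecutive integers with probability at least $c$. Wvhp, for every such interval, $\Omega(d)$ vertices of $U$ have degrees outside it. Taking the interval starting at $\delta$ proves the claim.

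Let $M$ be a matching of size $\lfloor n/2\rfloor$ in $G$ if $\delta$ is odd, and let $M$ be empty otherwise. Put $r=2\lfloor\delta/2\rfloor$ and $f(v)=d_{G\setminus M}(v)-r$. Then $f$ has even sum, and $d_G(v)-\delta\le f(v)=O(\theta\log n)$. If $G$ is complete, then $f=0$. Otherwise Lemma~\ref{factor}(ii), with $K=\log^2n$ and $B=K\theta$, gives an $f$-factor of $G\setminus M$. Deleting it leaves an $r$-regular graph with $r=(1-o(1))d$. By Lemma~\ref{half}, this decomposes into $r/2$ Hamilton cycles.
\end{proof}

\section{Converting 2-factors into Hamilton cycles}\label{sec:sparse}

In the remaining range, the vertices whose degree is close to the minimum are few and far apart. The spare edges at the other vertices suffice to turn $2$-factors into Hamilton cycles, provided that these have few cycles. We obtain such $2$-factors from the following result.

\begin{thm}[Christoph, Dragani\'c, Gir\~ao, Hurley, Michel and M\"uyesser~\cite{CDG}]\label{fewcycles}
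Every $j$-regular digraph on $n$ vertices has a $1$-factor with at most $4n(\log j+1)/j$ cycles.
\end{thm}

Let $P=v_1\dots v_k$ be a path in a graph $H$, and let $v_iv_k\in E(H)$ with $i<k-1$. The \emph{rotation} with fixed end $v_1$ and \emph{pivot} $v_i$ replaces $P$ by $v_1\dots v_iv_k\dots v_{i+1}$. We write $N_H(E)$ for the set of vertices outside $E$ with a neighbour in $E$.

\begin{lemma}[P\'osa~\cite{Po}]\label{posa}
Let $E$ be the set of last vertices of all paths obtained from $P$ by sequences of rotations in $H$ with fixed end $v_1$. If $N_H(E)\subseteq V(P)$, then $|N_H(E)|<2|E|$.
\end{lemma}

Give the pairs in $V=[n]$ independent uniform labels in $[0,1]$, and let $G(x)$ consist of the pairs with label at most $x/n$. As $x$ increases, $G(x)$ runs through the random graph process.

\begin{lemma}\label{window}
Let $0.99\log n\le d\le2\log^{1001}n$ and $s=d^{1/2}\log^{1/4}n$. With probability $1-n^{-\Omega(1)}$, for every $x\in[d,d+s]$ with $\delta(G(x))\ge2$, the graph $G(x)$ has property $\mathcal A_{\delta(G(x))}$.
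\end{lemma}

\begin{proof}[Proof of Theorem~\ref{process}]
Whp $G(0.99\log n)$ has an isolated vertex, and $G(2\log^{1001}n)$ has at least $\frac12n\log^{1001}n$ edges. The range between them is covered by polylogarithmically many of the intervals in Lemma~\ref{window}. The case of minimum degree $1$ is contained in~\cite{BF}. So the theorem follows from Lemmas~\ref{dense} and~\ref{window}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{window}]
Put $G^-=G(d-2s)$, $G^+=G(d+s)$ and $\Gamma=G(d-s)\setminus G^-$. Let $\rho=s/(100d)$, so that $\rho=o(1)$.

\smallskip
\textbf{Step 1: vertices of low degree.} Put $I(k,x)=k\log(k/x)-k+x$, and define $k^*\in(0,d)$ by $I(k^*,d)=0.95\log n$. Since $I(0,d)=d\ge0.99\log n$, we have $k^*=\Omega(d)$. Since $(d-k)^2/(2d)\le I(k,d)\le(d-k)^2/d$ for $k\le d$, we have $d-k^*=\Theta(\sqrt{d\log n})$. So within distance $O(s)$ of $(k^*,d)$, both partial derivatives of $I$ are $O(\sqrt{\log n/d})$, and $I$ varies by $o(\log n)$. Stirling's formula now gives
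\begin{equation}\label{tail}
\mathbb P(\mathrm{Bin}(N,x/n)\le k)=e^{-I(k,x)+O(\log d)}=n^{-0.95+o(1)}
\end{equation}
whenever $k=k^*+O(s)$, $x=d+O(s)$ and $N=n-O(n^{0.99})$.

Call a vertex \emph{low} if its degree in $G^-$ is at most $k^*+2s$, and let $S$ be the set of low vertices. With probability $1-n^{-\Omega(1)}$, the following hold.
\begin{itemize}
\item[(a)] $\delta(G^+)\le k^*$ and $|S|\le n^{0.1}$.
\item[(b)] Any two low vertices have distance at least $5$ in $G^+$.
\item[(c)] $G^-$ is $((d-2s)/n,\lambda)$-jumbled with $\lambda=O(\sqrt d)=o(s)$, and $G^-\cup\Gamma$ has $O(nd)$ edges.
\item[(d)] $\Gamma$ has at least $n\sqrt{\log n}/1200$ edges between any two disjoint sets of sizes at least $\rho n/2$ and $n/3$.
\end{itemize}
For the first part of (a), expose $G^+$ inside a fixed set of $\lceil n^{0.99}\rceil$ vertices. By Markov's inequality, we may assume that at least half of them are isolated in this subgraph. Their degrees in $G^+$ are independent, and (\ref{tail}) shows that wvhp one of them is at most $k^*$. The second part of (a) follows from (\ref{tail}) and Markov's inequality. So does (b), as the expected number of paths of length at most $4$ in $G^+$ with two low ends is $n^{-0.9+o(1)}$. Property (c) holds wvhp. For (d), the expected number of edges is at least $n\sqrt{\log n}/600$, and we take a union bound over at most $4^n$ pairs of sets.

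Reveal $G^-$, $\Gamma$ and the labels of all pairs meeting $S$. Call all other pairs \emph{fresh}. Conditionally on what has been revealed, the fresh pairs lie in $G(d)$ independently, each with probability at least $s/n$. To \emph{test} a fresh pair is to reveal whether it lies in $G(d)$.

Fix an integer $k$ with $2\le k\le k^*$. Let $x_k$ be the least $x\in[d,d+s]$ for which all low vertices have degree at least $k$ in $G(x)$, if there is one. If $\delta(G(x))=k$ for some $x$ in this interval, then $x_k\le x$. So by (a) it suffices to show that wvhp $G(x_k)$ has property $\mathcal A_k$.

Let $H$ consist of $G^-$ and the edges of $G(x_k)$ meeting $S$. This graph has been revealed, and $\delta(H)\ge k$. From now on we use only (c), (d), the bound on $|S|$, and the fact that low vertices have distance at least $5$ in $H$. These are all determined by the revealed information.

\smallskip
\noindent\textbf{Claim.} \emph{Let $M$ be a matching containing no untested fresh pair, and let $r$ be even with $2\le r\le\min\{k,\delta(H\setminus M)\}$. If $o(n^2)$ pairs have been tested so far, then wvhp we can find $r/2$ edge-disjoint Hamilton cycles in $G(x_k)\setminus M$ using $o(n^2)$ further tests.}

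\smallskip
If $k$ is even, we apply the claim with $M=\emptyset$ and $r=k$. If $k$ is odd, we first apply it with $M=\emptyset$ and $r=2$. We take a matching $M$ of size $\lfloor n/2\rfloor$ in the resulting cycle, and apply the claim again with $r=k-1$. So it remains to prove the claim.

\smallskip
\textbf{Step 2: the $2$-factors.} Choose $r$ edges of $H\setminus M$ at each low vertex. Each vertex outside $S$ has at most one low neighbour. Hence $(H\setminus M)-S$ has minimum degree at least $r+2s-2$, and each of its vertices needs $r-1$ or $r$ further edges to reach degree $r$. These numbers have even sum. So by (c) and Lemma~\ref{factor}(i), $H\setminus M$ has an $r$-regular spanning subgraph.

Take an Eulerian orientation of this subgraph and apply Theorem~\ref{fewcycles} repeatedly. We obtain edge-disjoint $2$-factors $F_1,\dots,F_{r/2}$ with $O(n\log^2d)$ cycles in total. We convert them into Hamilton cycles in turn.

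When treating $F_i$, let $H_i$ be obtained from $H\setminus M$ by deleting the edges of the Hamilton cycles already found and the edges of $F_{i+1},\dots,F_{r/2}$. Then $F_i\subseteq H_i$, and $\delta(H_i-S)\ge s$. We show that
\begin{equation}\label{expand}
|N_{H_i}(X)|\ge2|X|\quad\text{whenever }|X|\le\rho n.
\end{equation}
Put $X'=X\setminus S$. If $X'$ is nonempty and $|N_{H_i-S}(X')|<10|X'|$, then (c) gives $s|X'|\le(11\rho d+4\lambda)|X'|$, which is false. So $|N_{H_i-S}(X')|\ge10|X'|$.

Now choose two neighbours in $H_i$ of each vertex of $X\cap S$. The chosen vertices are distinct and lie outside $S$. Each vertex of $X'$ is within distance $2$ of at most one low vertex, so it equals or is adjacent to at most two chosen vertices. Therefore $|N_{H_i}(X)|\ge10|X'|+2|X\cap S|-2|X'|$, which proves (\ref{expand}).

\smallskip
\textbf{Step 3: rotations.} At any moment, let $\Gamma'$ consist of the edges of $\Gamma-S$ which are not in $M$ and have not yet been used. We will use at most three edges of $\Gamma$ and one fresh edge for each cycle of the $2$-factors. As $\log^2d=o(\sqrt{\log n})$, (d) implies that the following always holds:
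\begin{itemize}
\item[(e)] $\Gamma'$ has an edge between any two disjoint subsets of $V\setminus S$ of sizes at least $\rho n/2$ and $n/3$.
\end{itemize}

Delete an edge from $F_i$. We maintain a path $P$ which, together with some of the cycles of $F_i$, partitions $V$. Call a path \emph{good} if it has vertex set $V(P)$ and consists of edges of $P\cup H_i$ and at most two edges of $\Gamma'$. If an end of a good path has a neighbour outside $V(P)$ in $H_i\cup\Gamma'$, then we extend this path around the cycle containing that neighbour, and continue with the new path. So suppose that this does not happen.

Let $P'$ be a good path with at most one edge of $\Gamma'$, and fix one of its ends $a$. By Lemma~\ref{posa} and (\ref{expand}), rotations in $H_i\cup P'$ produce more than $\rho n$ different last vertices. Generate such paths one at a time, each by a single rotation of an earlier one, and stop when their set $E$ of last vertices has size $\lceil\rho n\rceil$. Each edge deleted in these rotations has an end in $E$. So if $w$ is not $a$, is not in $E$ and is not next to $E$ on $P'$, then $w$ has the same two neighbours on all these paths as on $P'$.

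By (e), at least $n/2$ vertices outside $E\cup\{a\}$ and not next to $E$ on $P'$ have a neighbour in $E$ in the graph $\Gamma'$. By our assumption, they all lie on $P'$. Using such a vertex $w$ as a pivot gives a good path from $a$ to one of the two neighbours of $w$ on $P'$. Hence at least $n/4$ vertices are joined to $a$ by good paths which have at most one more edge of $\Gamma'$ than $P'$.

Apply this first to $P$, and then to each of the resulting paths with its new end fixed. We find that $|V(P)|\ge n/2$, and that at least $n^2/32$ pairs are the ends of a good path. All but $o(n^2)$ of these pairs are fresh and untested. Test them until one is found to lie in $G(d)$. This closes a good path to a cycle $C$ on $V(P)$.

If $C$ is a Hamilton cycle, we move on to $F_{i+1}$. Otherwise there is an edge of $H_i\cup\Gamma'$ between $V(C)$ and $V\setminus V(C)$. This follows from (\ref{expand}) if $|V\setminus V(C)|\le\rho n$, and from (e) otherwise. We use this edge to join $C$ and another cycle into a path, and continue.

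Each round absorbs a cycle or completes a Hamilton cycle, so the stated bounds on the edges used are respected. In total we need $O(n\log^2d)$ successful tests. Each test succeeds with conditional probability at least $s/n$, and $\sqrt s/\log^2d\to\infty$. So wvhp $n^2/\sqrt s=o(n^2)$ tests suffice. The cycles we obtain are edge-disjoint and lie in $G(x_k)\setminus M$. This proves the claim, and hence the lemma.
\end{proof}

\end{document}
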